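\documentclass{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[a4paper,margin=38mm]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\F}{\mathbb F}
\newcommand{\Lie}{\mathfrak L}
\newcommand{\g}{\mathfrak g}
\newcommand{\Fol}{\operatorname{\text{F\o l}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{conj*}{Conjecture}

\begin{document}
\title{On the F\o lner function of residually nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the gap conjecture of Grigorchuk and Pansu for residually
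nilpotent groups: the F\o lner function of such a group is either
polynomial or at least exponential. More precisely, if some pro-$p$
completion of a finitely generated group has infinite rank, then every
finite set $\Omega$ in the group has at least
$|\Omega|/(6\log_2|\Omega|+2)$ outer neighbours. Return probabilities
then decay at least as fast as $\exp(-cn^{1/3})$. Both bounds are sharp up
to constants. The proof replaces $\Omega$ by a subcoalgebra of the graded
group ring, and applies equally to enveloping algebras and to the
symmetric algebras that define extensive amenability of modules.
\end{abstract}
\maketitle

Amenability becomes a quantitative notion as soon as one asks how large an
almost-invariant set has to be. Let $G$ be a group with finite symmetric
generating set $S$. For a finite set $\Omega\subseteq G$ write
$\partial\Omega=S\Omega\setminus\Omega$, and define the \emph{F\o lner
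function} by
\[
 \Fol(r)=\inf\bigl\{|\Omega|:\ \Omega\ne\varnothing,\
 |\partial\Omega|\le|\Omega|/r\bigr\}.
\]
It is polynomial for virtually nilpotent groups. By the inequality of
Coulhon and Saloff-Coste~\cite{CSC} it dominates the growth function, so it
is at least exponential for groups of exponential growth. Groups of
intermediate growth exist, but they are not expected to produce
intermediate F\o lner functions:

\begin{conj*}[Grigorchuk and Pansu; see~\cite{Gri14} and~\cite{EM}*{}]
The F\o lner function of a finitely generated group is either polynomial or
at least exponential.
\end{conj*}

A companion conjecture in~\cite{Gri14} predicts that the probability of
return of a random walk after $2n$ steps either decays polynomially or is
at most $\exp(-cn^{1/3})$.

The natural first class to consider is that of residually nilpotent groups.
It contains Grigorchuk's groups of intermediate growth, and a gap is known
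for its growth functions. Indeed, by Grigorchuk~\cite{Gri89} and Lubotzky
and Mann~\cite{LM}, a residually nilpotent group that is not virtually
nilpotent grows at least like $\exp(\sqrt n)$. This gives
$\Fol(r)\ge\exp(c\sqrt r)$, and return probabilities at most
$\exp(-cn^{1/5})$. To my knowledge these were the best bounds valid for the
whole class. Stronger bounds are known for particular groups, in which one
can exhibit many independent short elements; see Erschler~\cite{Ers} and
Erschler and Zheng~\cite{EZ}.

The main results of this article are the following.

\begin{mainthm}[= Theorem~\ref{thm:gap}]\label{main:gap}
Let $G$ be a finitely generated residually nilpotent group. Either $G$ is
virtually nilpotent, or there is $c>0$ such that $\Fol(r)\ge2^{cr-1}$ for
all $r>0$.
\end{mainthm}

The companion conjecture follows for the same groups, and so does the fact
that those of intermediate growth have infinite Assouad--Nagata dimension;
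see Corollary~\ref{cor:consequences}. Behind Theorem~\ref{main:gap} lies an
inequality whose constants depend neither on the group, nor on its
generators, nor on the prime:

\begin{mainthm}[= Theorem~\ref{thm:prop}]\label{main:prop}
Let $G$ be a finitely generated group whose pro-$p$ completion has infinite
rank (equivalently, is not $p$-adic analytic) for some prime $p$. Then
every non-empty finite $\Omega\subseteq G$ satisfies
\[
 |\partial\Omega|\ge\frac{|\Omega|}{6\log_2|\Omega|+2}.
\]
In particular $\Fol(r)\ge2^{(r-2)/6}$.
\end{mainthm}

The proof takes place in a Hopf algebra, and its starting point is
Bartholdi's linearization of lamplighter constructions~\cite{Bext}. There a
set of lamps becomes a module $M$, lighting a lamp becomes multiplication
by a primitive element of $\Sym(M)$, and finite sets become subspaces or
subcoalgebras, which are compared with the group through the augmentation
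filtration. The module $M$ is called \emph{extensively amenable} when
$\Sym(M)$ has subspaces that are almost invariant both under multiplication
and under the induced action. For locally finite $M$, the subspaces given
in~\cite{Bext} have polynomial size. Over a Lie algebra, every other module
requires exponential size:

\begin{mainthm}[= Theorem~\ref{thm:sym}]\label{main:sym}
Let $M$ be a module over a Lie algebra $\g$, let $V\le\g$ be
finite-dimensional, and let $y\in M$ lie in no finite-dimensional
$V$-stable subspace. Then every nonzero finite-dimensional $E\le\Sym(M)$
satisfies
\[
 \dim\frac{E+VE+yE}{E}\ge\frac{\dim E}{6\log_2\dim E+2}.
\]
\end{mainthm}

By the Poincar\'e--Birkhoff--Witt theorem, an enveloping algebra may be
treated as such a lamplighter, with the adjoint module as lamps. Each
generator then plays two roles: it lights one lamp, and it moves the
others. This leads to an isoperimetric counterpart of the
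$\exp(\sqrt n)$ lower bound for the growth of enveloping algebras, for
which see Smith~\cite{Smi}:

\begin{mainthm}[= Theorem~\ref{thm:lie}]\label{main:lie}
Let $\g$ be an infinite-dimensional Lie algebra over any field, generated
by a finite-dimensional subspace $V$. Then every nonzero finite-dimensional
$E\le U(\g)$ satisfies
\[
 \dim\frac{E+VE}{E}\ge\frac{\dim E}{6\log_2\dim E+2}.
\]
The same holds for subcoalgebras $E$ of the restricted enveloping algebra
$u(\Lie)$, for every restricted Lie algebra $\Lie$ containing $\g$.
\end{mainthm}

Here is the difficulty. If the generators move $E$ by a proportion
$\epsilon$, we would like to find about $1/\epsilon$ independent Lie
elements, each of which moves $E$ by less than one half. The obvious
estimate for an iterated bracket doubles with each generator, which is far
too wasteful. A linear estimate does hold for $(\ad x)^jy$, but in a nil
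Lie algebra these elements vanish for large $j$. The remedy is to let $x$
depend generically on a time variable, and to replace $\ad x$ by the
connection $d/dt+\ad x(t)$. The linear estimate survives, and the iterates
of $y$ become linearly independent.

I do not prove the conjecture for all groups. That would imply the gap
conjecture for growth; see the end of Section~\ref{sec:sharp}.

\subsection*{Acknowledgments and sources}
The framework comes from~\cite{Bext} and its
predecessor~\cite{Bhopf}: primitive elements as lamps, subcoalgebras as
F\o lner sets, and passage to leading symbols. The use of the restricted
Lie algebra of a group, and the reduction to a single prime in
Section~\ref{sec:gap}, follow~\cite{Gri89,LM}. Lemma~\ref{lem:entropy}
combines the ordering and entropy arguments of Gromov~\cite{Gro} with the
hypercube count of Erschler~\cite{Ers}. Lemma~\ref{lem:cyclic} is an
algebraic form of a principle from control theory, that generic controls
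are nonsingular; see Sontag~\cite{Son}. The step I believe to be new is its
combination with Lemma~\ref{lem:transport}.

\section{Two lemmas on a generic connection}\label{sec:connection}

For a finite-dimensional subspace $E$ of a module, and an operator or a
space of operators $a$, put
\[
 b_E(a)=\dim(E+aE)-\dim E.
\]
Fix a field $\Bbbk$, of arbitrary characteristic, and an integer $d\ge1$.
Let
\[
 \K=\Bbbk(t_{i,j}:1\le i\le d,\ j\ge0)
\]
be the field of rational functions in the independent variables $t_{i,j}$.
Let $\delta$ be the $\Bbbk$-derivation of $\K$ with
$\delta t_{i,j}=t_{i,j+1}$.

If $M$ is a $\Bbbk$-vector space with endomorphisms $x_1,\dots,x_d$, the
\emph{generic connection} on $\K\otimes M$ is
\[
 \nabla=\delta\otimes1+\sum_{i=1}^dt_{i,0}\otimes x_i.
\]
It is additive, and satisfies
$\nabla(\lambda w)=(\delta\lambda)w+\lambda\nabla w$ for $\lambda\in\K$ and
$w\in\K\otimes M$. We identify $M$ with $1\otimes M$. Dimensions of
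$\K$-subspaces are always taken over $\K$.

\begin{lem}[Cyclic vector]\label{lem:cyclic}
Let $y\in M$ and $m\ge1$. Suppose that the smallest subspace of $M$
containing $y$ and stable under $x_1,\dots,x_d$ has dimension at least $m$.
Then $y,\nabla y,\dots,\nabla^{m-1}y$ are linearly independent over $\K$.
\end{lem}
\begin{proof}
Otherwise, for some $j<m$, the vector $\nabla^jy$ lies in the $\K$-span $W$
of $y,\dots,\nabla^{j-1}y$. Then $y\in W$, $\nabla W\subseteq W$ and
$\dim W<m$.

Let $D_{i,l}=\partial/\partial t_{i,l}$ act on the first factor of
$\K\otimes M$. Evaluating on the variables shows that
$[D_{i,l},\delta]=D_{i,l-1}$ for $l\ge1$, and that $[D_{i,0},\delta]=0$.
Therefore
\begin{equation}\label{eq:descent}
 [D_{i,l},\nabla]=D_{i,l-1}\quad(l\ge1),\qquad
 [D_{i,0},\nabla]=1\otimes x_i.
\end{equation}
A basis of $W$ involves only finitely many variables. For large $l$ the
operator $D_{i,l}$ thus kills this basis, and so preserves $W$ by the
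Leibniz rule. Descending induction on $l$, using~\eqref{eq:descent}, shows
that every $D_{i,l}$ preserves $W$, and finally that $1\otimes x_i$ does.
Hence $W$ contains every vector $x_{i_1}\cdots x_{i_k}y$. These span a
space of dimension at least $m$, a contradiction.
\end{proof}

Now let $\Lie$ be a Lie algebra over $\Bbbk$, and let
$x_1,\dots,x_d$ span a subspace $V\le\Lie$. Write $\nabla$ for the generic
connection on $\K\otimes\Lie$ defined by $\ad x_1,\dots,\ad x_d$.

\begin{lem}[Linear transport]\label{lem:transport}
Let $N$ be an $\Lie$-module, let $E\le N$ be finite-dimensional, and let
$y\in V$. Then for all $j\ge0$
\[
 b_{\K\otimes E}(\nabla^jy)\le(3j+1)\,b_E(V).
\]
\end{lem}
\begin{proof}
Let $X$ be the generic connection on $\K\otimes N$ defined by the action of
$x_1,\dots,x_d$. For $v\in\K\otimes\Lie$, the operator $Xv-vX$ on
$\K\otimes N$ is the action of $\nabla v$. By induction,
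\begin{equation}\label{eq:expand}
 (\nabla^jy)f=\sum_{l=0}^j(-1)^l\binom jl X^{j-l}yX^lf
 \qquad(f\in\K\otimes N).
\end{equation}
Put $\beta=b_E(V)$, $E_0=\K\otimes E$ and $E^+=\K\otimes(E+VE)$, so that
$\dim E^+/E_0=\beta$. Since $\delta\otimes1$ preserves $E_0$, both $XE_0$
and $yE_0$ are contained in $E^+$.

We first enlarge $E_0$. Define $E_{l+1}=E_l+XE_l$. These are
$\K$-subspaces, because $\lambda Xf=X(\lambda f)-(\delta\lambda)f$. The
same identity shows that, for $l\ge1$, the map $X$ induces a $\K$-linear
surjection $E_l/E_{l-1}\to E_{l+1}/E_l$. As $E_1\le E^+$, we obtain
\begin{equation}\label{eq:outer}
 \dim E_j/E_0\le j\beta.
\end{equation}

We next shrink $E_0$. Impose on $f\in E_0$ the following $2j+1$ conditions,
in this order:
\[
 yf\in E_0,\quad Xf\in E_0,\quad yXf\in E_0,\quad\dots,\quad
 X^jf\in E_0,\quad yX^jf\in E_0.
\]
Each of them cuts out a $\K$-subspace of codimension at most $\beta$ in the
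space defined by the previous ones. To see this, use
\[
 X^l(\lambda f)=\lambda X^lf+
 \sum_{k<l}\binom lk(\delta^{l-k}\lambda)X^kf.
\]
On the space defined by the conditions that precede ``$X^lf\in E_0$'', the
map $f\mapsto X^lf+E_0$ is $\K$-linear and takes values in $E^+/E_0$. On
the space defined by those that precede ``$yX^lf\in E_0$'', the same is
true of $f\mapsto yX^lf+E_0$. In both cases the new condition defines the
kernel.

All the conditions together thus define a subspace $E'\le E_0$ of
codimension at most $(2j+1)\beta$. By~\eqref{eq:expand} we have
$(\nabla^jy)E'\le E_j$. Since $\nabla^jy$ acts $\K$-linearly, it follows
from~\eqref{eq:outer} that
\[
 b_{E_0}(\nabla^jy)\le\dim E_0/E'+\dim E_j/E_0\le(3j+1)\beta.\qedhere
\]
\end{proof}

\section{Symmetric and enveloping algebras}\label{sec:hopf}

A subspace that is almost invariant under many independent primitive
elements must be exponentially large. In the restricted case this requires
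the coalgebra structure, as an example in Section~\ref{sec:sharp} shows.

\begin{lem}\label{lem:entropy}
Let $\Lie$ be a Lie algebra over a field, and let $e_1,\dots,e_m\in\Lie$ be
linearly independent. Let $E\ne0$ be finite-dimensional, and suppose that
either
\begin{enumerate}
\item $E$ is a subspace of $U(\Lie)$; or
\item $\Lie$ is restricted, in characteristic $p$, and $E$ is a
subcoalgebra of $u(\Lie)$.
\end{enumerate}
Then
\[
 \log_2\dim E\ge\sum_{i=1}^m\Bigl(1-\frac{b_E(e_i)}{\dim E}\Bigr).
\]
\end{lem}
\begin{proof}
Extend the $e_i$ to a totally ordered basis $(e_i)_{i\in I}$ of $\Lie$. The
ordered monomials $e^\alpha$ form a basis of the enveloping algebra. Here
$\alpha$ ranges over the finitely supported families of non-negative
integers, subject in case~(2) to $\alpha_i<p$. Order the exponents by total
degree, and then lexicographically; this order is compatible with addition.
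Let $\Lambda$ be the set of leading exponents of the nonzero elements of
$E$, so that $|\Lambda|=\dim E$. Write $1_i$ for the exponent of $e_i$.

Call $\alpha\in\Lambda$ \emph{$i$-isolated} if no other element of
$\Lambda$ agrees with it outside the coordinate $i$. We claim that at most
$b_E(e_i)$ elements are $i$-isolated.

Let $f\in E$ have leading exponent $\alpha$. Then $e_if$ has leading
exponent $\alpha+1_i$, provided that $\alpha_i<p-1$ in case~(2). This holds
because reordering a product, or applying the relation $e_i^p=e_i^{[p]}$,
only creates terms of smaller degree.

In case~(2), the proviso is satisfied by every $i$-isolated $\alpha$.
Indeed,
\[
 \Delta(e^\alpha)=\sum_{\gamma\le\alpha}\prod_{k\in I}
 \binom{\alpha_k}{\gamma_k}\,e^\gamma\otimes e^{\alpha-\gamma},
\]
the sum being over coordinatewise smaller exponents. Taking the coefficient
of $e_i$ in the first tensor factor gives the linear map
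$e^\alpha\mapsto\alpha_ie^{\alpha-1_i}$, which preserves the subcoalgebra
$E$. If $\alpha\in\Lambda$ and $0<\alpha_i<p$, it follows that
$\alpha-1_i\in\Lambda$. So an $i$-isolated exponent has
$\alpha_i=0<p-1$.

In both cases, then, each $i$-isolated $\alpha$ yields a leading exponent
$\alpha+1_i$ of $E+e_iE$ that is not in $\Lambda$. This proves the claim.

Now let $A=(A_k)_{k\in I}$ be a uniformly distributed element of $\Lambda$,
and let $H$ denote entropy in base $2$. Only finitely many coordinates of
$A$ are non-constant. By the chain rule, and since conditioning decreases
entropy,
\[
 \log_2|\Lambda|=H(A)\ge\sum_{i=1}^mH\bigl(A_i\mid A_k:k\ne i\bigr).
\]
Given the other coordinates, $A_i$ is uniformly distributed on at least two
values, unless $A$ is $i$-isolated. The $i$th term is therefore at least
$1-b_E(e_i)/|\Lambda|$.
\end{proof}

The three lemmas combine as follows.

\begin{prop}\label{prop:main}
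Let $\Lie$ be a Lie algebra over $\Bbbk$, let $V\le\Lie$ be
finite-dimensional, and let $y\in V$ lie in no finite-dimensional subspace
stable under $\ad V$. Let $E\ne0$ be finite-dimensional, and suppose that
one of the following holds:
\begin{enumerate}
\item $E$ is a subspace of $U(\Lie)$;
\item $\Lie$ is restricted and $E$ is a subcoalgebra of $u(\Lie)$;
\item $\Lie=M\rtimes\g$ for a $\g$-module $M$ containing $y$, and $E$ is a
subspace of $\Sym(M)$, on which $M$ acts by multiplication and $\g$ by
derivations.
\end{enumerate}
Then $b_E(V)\ge\dim E/(6\log_2\dim E+2)$.
\end{prop}
\begin{proof}
Put $h=\log_2\dim E$, $\epsilon=b_E(V)/\dim E$ and $m=\lfloor2h\rfloor+1$.
Choose a basis $x_1,\dots,x_d$ of $V$, and form $\K$ and $\nabla$ as in
Section~\ref{sec:connection}. By Lemma~\ref{lem:cyclic}, the elements
\[
 v_j=\nabla^jy\in\K\otimes\Lie\qquad(0\le j<m)
\]
are linearly independent. By Lemma~\ref{lem:transport}, they satisfy
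$b_{\K\otimes E}(v_j)\le(3j+1)\epsilon\dim E$.

We apply Lemma~\ref{lem:entropy} over the field $\K$. This is legitimate in
cases~(1) and~(2), because enveloping algebras, restricted enveloping
algebras and subcoalgebras are compatible with extension of scalars. In
case~(3), $M$ is an ideal of $\Lie$, so the $v_j$ lie in $\K\otimes M$; and
$\K\otimes\Sym(M)$ is the enveloping algebra of the abelian Lie algebra
$\K\otimes M$. In all cases,
\[
 h\ge\sum_{j=0}^{m-1}\bigl(1-(3j+1)\epsilon\bigr)
  =m-\frac{m(3m-1)}2\,\epsilon.
\]
Since $h\le m/2$, this gives $\epsilon\ge1/(3m-1)$; and $3m-1\le6h+2$.
\end{proof}

\begin{thm}\label{thm:sym}
Let $M$ be a module over a Lie algebra $\g$, let $V\le\g$ be
finite-dimensional, and let $y\in M$ lie in no finite-dimensional
$V$-stable subspace. Then every nonzero finite-dimensional $E\le\Sym(M)$
satisfies
\[
 b_E(V+\Bbbk y)\ge\dim E/(6\log_2\dim E+2).
\]
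\end{thm}
\begin{proof}
Apply case~(3) of Proposition~\ref{prop:main} to the subspace $V+\Bbbk y$
of $M\rtimes\g$.
\end{proof}

\begin{thm}\label{thm:lie}
Let $\g$ be an infinite-dimensional Lie algebra generated by a
finite-dimensional subspace $V$. Let $E\ne0$ be a finite-dimensional
subspace of $U(\g)$, or a finite-dimensional subcoalgebra of $u(\Lie)$ for
a restricted Lie algebra $\Lie\ge\g$. Then
\[
 b_E(V)\ge\dim E/(6\log_2\dim E+2).
\]
\end{thm}
\begin{proof}
Let $x_1,\dots,x_d$ be a basis of $V$. The algebra $\g$ is spanned by the
elements $(\ad x_{i_1})\cdots(\ad x_{i_k})x_i$. It is thus the sum of the
$d$ subspaces generated under $\ad V$ by the individual $x_i$, and one of
these is infinite-dimensional. Take the corresponding $x_i$ as $y$ in
Proposition~\ref{prop:main}.
\end{proof}

\section{Group algebras and pro-$p$ completions}\label{sec:groups}

In this section $G$ is generated by a finite set $S$, which need not be
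symmetric, and $\Bbbk=\F_p$. Let $\varpi$ be the augmentation ideal of
$\Bbbk G$, and put
\[
 \gr\Bbbk G=\bigoplus_{n\ge0}\varpi^n/\varpi^{n+1},\qquad
 D_n=G\cap(1+\varpi^n),\qquad
 \Lie=\bigoplus_{n\ge1}\Lie_n=\bigoplus_{n\ge1}D_n/D_{n+1}.
\]
We use two classical theorems.
\begin{itemize}
\item (Jennings, Quillen~\cite{Qui}.) The space $\Lie$ is a graded
restricted Lie algebra, and $g\mapsto g-1$ induces an isomorphism of graded
Hopf algebras $u(\Lie)\simeq\gr\Bbbk G$.
\item (Lazard; see~\cite[Theorem~11.4]{DDMS}.) If $\Lie_n=0$ for some
$n\ge1$, then the pro-$p$ completion of $G$ has finite rank.
\end{itemize}
The space $\Lie_1=\varpi/\varpi^2$ is spanned by the classes of the $s-1$
with $s\in S$. It generates $\gr\Bbbk G$ as an algebra, and hence $\Lie$ as
a restricted Lie algebra.

\begin{lem}\label{lem:infinite}
If the pro-$p$ completion of $G$ has infinite rank, then the ordinary Lie
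subalgebra $\g\le\Lie$ generated by $\Lie_1$ is infinite-dimensional.
\end{lem}
\begin{proof}
Let $P$ be the span of the elements $e^{[p^k]}$, with $k\ge0$ and $e$ in a
homogeneous basis of $\g$. From $\ad(e^{[p^k]})=(\ad e)^{p^k}$ we get
$[P,P]\le\g\le P$. By Jacobson's formula for the $p$th power of a sum, $P$
is then a restricted subalgebra, so $P=\Lie$.

If $\g$ were finite-dimensional, $\Lie$ would be concentrated in degrees
$ap^k$ with $a$ in a finite set. Some $\Lie_n$ would vanish, contrary to
Lazard's theorem.
\end{proof}

The next lemma is the leading-symbol argument of~\cite[\S3]{Bext}
and~\cite[\S7]{Bhopf}. We need to keep track of both the dimension and the
coproduct. For $W\le\Bbbk G$, write $\gr W$ for the span of the images of
the spaces $W\cap\varpi^n$ in $\varpi^n/\varpi^{n+1}$.

\begin{lem}\label{lem:graded}
Suppose that $G$ is residually a finite $p$-group, and let
$\Omega\subseteq G$ be finite. Then $E=\gr\Bbbk\Omega$ is a subcoalgebra of
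$u(\Lie)$, with
\[
 \dim E=|\Omega|,\qquad b_E(\Lie_1)\le|\partial\Omega|.
\]
\end{lem}
\begin{proof}
Put $\Omega^+=\Omega\cup S\Omega$. This set injects into a finite $p$-group
quotient of $G$, whose augmentation ideal is nilpotent. Hence
$\Bbbk\Omega^+\cap\varpi^n=0$ for large $n$, and $\dim\gr W=\dim W$ for
every $W\le\Bbbk\Omega^+$. For $s\in S$ and $f\in\Bbbk\Omega\cap\varpi^n$
we have $(s-1)f\in\Bbbk\Omega^+\cap\varpi^{n+1}$. Therefore
$E+\Lie_1E\le\gr\Bbbk\Omega^+$, and both numerical statements follow.

Choose a basis $(f_a)$ of $\Bbbk\Omega$ whose leading symbols $\bar f_a$
form a basis of $E$. Since $\Delta(g)=g\otimes g$ for $g\in G$, we may
write $\Delta(f_a)=\sum c_{a'a''}f_{a'}\otimes f_{a''}$. Let $n$ be the
degree of $\bar f_a$. Then
$\Delta(f_a)\in\sum_i\varpi^i\otimes\varpi^{n-i}$. The tensors
$\bar f_{a'}\otimes\bar f_{a''}$ are linearly independent, so only terms of
total degree at least $n$ can occur in $\Delta(f_a)$. Those of degree
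exactly $n$ give $\Delta(\bar f_a)\in E\otimes E$.
\end{proof}

\begin{thm}\label{thm:prop}
If the pro-$p$ completion of $G$ has infinite rank, then every non-empty
finite $\Omega\subseteq G$ satisfies
\begin{equation}\label{eq:main}
 |\partial\Omega|\ge\frac{|\Omega|}{6\log_2|\Omega|+2}.
\end{equation}
\end{thm}
\begin{proof}
Suppose first that $G$ is residually a finite $p$-group. By
Lemmas~\ref{lem:infinite} and~\ref{lem:graded}, Theorem~\ref{thm:lie}
applies to $V=\Lie_1$ and $E=\gr\Bbbk\Omega$, and gives~\eqref{eq:main}.

In general, let $\pi\colon G\to\bar G$ be the map onto the image of $G$ in
its pro-$p$ completion. The group $\bar G$ is residually a finite $p$-group
and has the same pro-$p$ completion as $G$. So~\eqref{eq:main} holds in
$\bar G$, for the generating set $\pi(S)$. For integers $k\ge1$ put
\[
 \Omega_k=\{g\in\bar G:|\Omega\cap\pi^{-1}(g)|\ge k\}.
\]
Then $\sum_k|\Omega_k|=|\Omega|$. Every point of
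$\Omega_k\cup\pi(S)\Omega_k$ has at least $k$ preimages in
$\Omega\cup S\Omega$, so
$\sum_k|\Omega_k\cup\pi(S)\Omega_k|\le|\Omega\cup S\Omega|$. Subtracting,
and using $|\Omega_k|\le|\Omega|$, we obtain
\[
 |\partial\Omega|\ge\sum_k|\partial\Omega_k|
 \ge\sum_k\frac{|\Omega_k|}{6\log_2|\Omega|+2}
 =\frac{|\Omega|}{6\log_2|\Omega|+2}.\qedhere
\]
\end{proof}

\section{Residually nilpotent groups}\label{sec:gap}

From now on $S$ is again symmetric. Say that $G$ has \emph{exponential
isoperimetry} if there is $c>0$ such that
\begin{equation}\label{eq:expiso}
 |\partial\Omega|\ge\frac{c\,|\Omega|}{\log_2(2|\Omega|)}
 \qquad\text{for all non-empty finite }\Omega\subseteq G.
\end{equation}
This implies $\Fol(r)\ge2^{cr-1}$. Changing $S$ only affects the value of
$c$. The property passes from a finitely generated subgroup to the whole
group, as one sees by cutting $\Omega$ along cosets.

Groups of exponential growth have exponential isoperimetry. Indeed,
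by~\cite{CSC} there is $c_S>0$ such that
$|\partial\Omega|\ge c_S|\Omega|/R$ whenever the ball of radius $R$ has at
least $2|\Omega|$ elements.

\begin{thm}\label{thm:gap}
A finitely generated residually nilpotent group is either virtually
nilpotent or has exponential isoperimetry.
\end{thm}
\begin{proof}
Let $G$ be such a group, and suppose that~\eqref{eq:expiso} fails for every
$c>0$. Then $G$ has subexponential growth, and by Theorem~\ref{thm:prop}
all its pro-$p$ completions have finite rank.

Let $G_p$ be the image of $G$ in its pro-$p$ completion. A pro-$p$ group of
finite rank is linear over $\Z_p$, see~\cite[Theorem~7.19]{DDMS}. A
finitely generated linear group of subexponential growth is virtually
nilpotent, by the Tits alternative~\cite{Tit} and the Milnor--Wolf theorem.
So every $G_p$ is virtually nilpotent.

Let $(\gamma_n)$ be the lower central series of $G$. Finitely generated
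torsion-free nilpotent groups are residually finite
$2$-groups~\cite{Gru}, so every torsion-free nilpotent quotient of $G$ is a
quotient of $G_2$. The Hirsch lengths of the groups $G/\gamma_n$ are
therefore bounded, and $\gamma_n/\gamma_{n+1}$ is finite for some $n$. Let
$\Pi$ be the set of primes dividing its order. For $k\ge n$, the group
$\gamma_{k+1}/\gamma_{k+2}$ is a quotient of
$(\gamma_k/\gamma_{k+1})\otimes(G/\gamma_2)$. It follows that every
$\gamma_n/\gamma_k$ is a finite $\Pi$-group.

Consider $1\ne g\in\gamma_n$. It survives in some $G/\gamma_k$, and hence
in a finite quotient of $G/\gamma_k$. That quotient is the direct product
of its Sylow subgroups, and the image of $g$ in it is a $\Pi$-element. So
$g$ survives in $G_p$ for some $p\in\Pi$. Thus $G$ embeds in
\[
 G/\gamma_n\times\prod_{p\in\Pi}G_p,
\]
which is virtually nilpotent because $\Pi$ is finite.
\end{proof}

In the virtually nilpotent case the F\o lner function is polynomial: growth
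is polynomial, so some ball of radius $O(r\log r)$ satisfies
$|\partial\Omega|\le|\Omega|/r$. This proves the conjecture of Grigorchuk
and Pansu for residually nilpotent groups. As is done for growth
in~\cite{Gri12}, the class may be enlarged.

\begin{cor}\label{cor:extension}
Let $G$ be finitely generated, with a residually nilpotent normal subgroup
$N$ such that $G/N$ is solvable. Then $G$ is either virtually nilpotent or
has exponential isoperimetry. This applies in particular to residually
supersolvable groups.
\end{cor}
\begin{proof}
We may assume that $G$ has subexponential growth. Then $N$ is finitely
generated, by a theorem of Rosset~\cite{Ros}. If $N$ has exponential
isoperimetry, so does $G$. Otherwise $N$ is virtually nilpotent by
Theorem~\ref{thm:gap}. In that case $G$ is elementary amenable and of
subexponential growth, so it is virtually nilpotent by Chou's
theorem~\cite{Cho}.

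The derived subgroup of a supersolvable group is nilpotent, so for a
residually supersolvable group we may take $N=[G,G]$.
\end{proof}

\begin{cor}\label{cor:consequences}
Let $G$ be as in Corollary~\ref{cor:extension}, and not virtually
nilpotent.
\begin{enumerate}
\item For every symmetric probability measure $\mu$ on $G$ with finite
generating support, there are $C,c>0$ with
$\mu^{*2n}(1)\le C\exp(-cn^{1/3})$ for all $n$.
\item If $G$ has subexponential growth, then its Assouad--Nagata dimension
is infinite.
\end{enumerate}
\end{cor}
\begin{proof}
The inequality~\eqref{eq:expiso} implies the bound in~(1) by the standard
passage from isoperimetry to Nash inequalities; see~\cite[\S14]{Woe}.

For~(2) we follow Erschler and Mitrofanov~\cite[Claim~5.1]{EM}, who derived
this conclusion conditionally on the conjecture. In an amenable group of
finite Assouad--Nagata dimension, for every $r\ge1$ a ball of radius $O(r)$
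contains a non-empty set with $|\partial\Omega|\le|\Omega|/r$;
see~\cite{Now,EM}. If the growth is subexponential, then so is the
F\o lner function, contrary to~\eqref{eq:expiso}.
\end{proof}

\section{Sharpness and limits}\label{sec:sharp}

The lamplighter group $(\Z/p)\wr\Z$ shows that the results on groups are
sharp up to constants. It is residually a finite $p$-group, and its pro-$p$
completion has infinite rank. Let $t$ be the shift and $a$ a lamp, and let
$B$ be the subgroup generated by the $t^{-j}at^j$ with $0\le j<r$. The set
\[
 \Omega=\bigcup_{0\le j<r}t^jB
\]
has $rp^r$ elements and is invariant under $a$. For $S=\{a,t\}$ it
satisfies $|\partial\Omega|=|\Omega|/r$. Taking $p=2$, we see that the
constant $6$ in~\eqref{eq:main} cannot be replaced by any number smaller
than $1$. Return probabilities on this group are of order $\exp(-n^{1/3})$,
up to constants in the exponent; see~\cite[\S15]{Woe}.

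The same group shows why subcoalgebras are needed in the restricted case of
Theorem~\ref{thm:lie}. Let $\sigma\in\F_pG$ be the sum of the elements of
$B$, and let $W$ be the span of the $t^j\sigma$ with $0\le j<r$. Then
$aW=W$ and $b_W(t)=1$. The subspace $\gr W\le u(\Lie)$ therefore has
dimension $r$ and satisfies $b_{\gr W}(\Lie_1)\le1$, which violates the
inequality for large $r$.

For ordinary enveloping algebras, take the positive Witt algebra
$\g=\bigoplus_{n\ge1}\Q e_n$, generated by $V=\langle e_1,e_2\rangle$. Let
$E_N\le U(\g)$ be spanned by the elements of degree at most $N$. Counting
partitions gives $\log\dim E_N=O(\sqrt N)$, and $E_N+VE_N\le E_{N+2}$. By
the pigeonhole principle, for each $R$ there is $N\in[R,3R]$ with
\[
 b_{E_N}(V)/\dim E_N=O(R^{-1/2})=O(1/\log\dim E_N).
\]
So Theorem~\ref{thm:lie} is also sharp up to constants.

Finally, apply~\eqref{eq:expiso} to balls. The logarithm $h_n$ of the
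volume of the ball of radius $n$ satisfies $h_{n+1}\ge h_n+c'/(h_n+1)$ for
some $c'>0$, so it grows at least like $\sqrt n$. Theorem~\ref{thm:gap}
thus contains the growth bound of~\cite{Gri89,LM}. For the same reason, the
full conjecture of Grigorchuk and Pansu would imply the gap conjecture for
growth. By Theorem~\ref{thm:prop}, in any counterexample all pro-$p$
completions of all finitely generated subgroups have finite rank. The
method of this article says nothing about such groups.

\end{document}
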